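# A mod 24 index theorem for string manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that 24 copies of any closed string manifold of dimension $4m-1$ form a string boundary. Its secondary index invariants, twisted by arbitrary tangential bundles, are indices mod 24 on the bounding manifold. The number 24 is optimal. The main step is a proof that the torsion of the string bordism ring has exponent 24. For every $m\neq25$ we also decide whether all string manifolds of dimension $4m-1$ are spin boundaries.

## 1 Introduction

### 1.1 The results

Bunke and Naumann [BN] used $\eta$-invariants to define a secondary Witten genus
$$b^{an}:MString_{4m-1}\to T_{2m}=\mathbb R[[q]]/(\mathbb Z[[q]]+\mathcal M^{\mathbb R}_{2m}),$$
where $\mathcal M^{\mathbb R}_{2m}$ is the space of real modular forms of weight $2m$. Let $\sigma:MString\to tmf$ be the orientation of [AHR]. Their secondary index theorem identifies $b^{an}$ with a homotopy theoretic invariant $b^{tmf}\circ\sigma$ on the subgroup
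$$A_{4m-1}=\ker(MString_{4m-1}\to MSpin_{4m-1}).$$
We prove an index theorem which holds on the whole group, for all twists, and with the best possible denominator.

Every $\rho\in\Lambda:=\mathbb Z[\lambda^1,\lambda^2,\dots]$ assigns to a manifold $M$ the real virtual bundle $\rho(TM-\dim M)$. Fix a series $\rho\in\Lambda[[q]]$, and let $\Phi_\rho$ be the part of degree $4m$ of $\hat A\cdot\mathrm{ch}(\rho)$. It is a polynomial in the Pontrjagin classes with coefficients in $\mathbb Q[[q]]$. Choose a real subspace $\mathcal M\subset\mathbb R[[q]]$ and a decomposition
$$\Phi_\rho=p_1\tilde\Phi+\Theta$$
such that the coefficients of $\Theta$ lie in $\mathcal M$. This is always possible with $\dim\mathcal M<\infty$. Put $T=\mathbb R[[q]]/(\mathbb Z[[q]]+\mathcal M)$.

A geometric string structure on a closed $(4m-1)$-manifold $M$ provides a three-form $H_M$ with $2\,dH_M=p_1$. We set
$$b^{an}_\rho(M):=\Big[\kappa_m\Big(\eta_\rho(M)+2\int_M H_M\wedge\tilde\Phi\Big)\Big]\in T .$$
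Here $\eta_\rho$ is the series of $\eta$-invariants of the twisted Dirac operators, and $\kappa_m$ is $1$ for even $m$ and $\frac12$ for odd $m$. The Witten series $\rho=\bigotimes_k Sym_{q^k}$, with $\mathcal M=\mathcal M_{2m}^{\mathbb R}$, gives $b^{an}$. In Subsection 4.1 we define the topological invariant $b^{top}_\rho$ and the Atiyah–Patodi–Singer index $\mathrm{ind}_\rho(V)\in\mathbb Z[[q]]$ of a manifold with boundary.

**Theorem 1.1.** *Let $M$ be a closed string manifold of dimension $4m-1$. There is a compact string manifold $V$ whose boundary consists of 24 copies of $M$. For every such $V$ and every $\rho$,*
$$b^{an}_\rho(M)=\Big[\tfrac1{24}\,\mathrm{ind}_\rho(V)\Big]=b^{top}_\rho(M)\quad\text{in } T .$$
*The number 24 cannot be replaced by a smaller one.*

For example, if $\rho\in\Lambda$ and $\Phi_\rho$ is divisible by $p_1$, we may take $\mathcal M=0$. In physical terms, when a local gravitational anomaly is cancelled by the Green–Schwarz mechanism, the remaining global anomaly is a 24th root of unity, in every dimension.

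The existence of $V$ is a case of the following result.

**Theorem 1.2.** *The torsion subgroup of $MString_*$ has exponent 24.*

Our method also answers the first open problem of [BN, §1.5] in all dimensions but one.

**Theorem 1.3.** *Let $m\ne25$. Then $A_{4m-1}=MString_{4m-1}$ if and only if $m\le24$ or $m\in\{26,28\}$.*

Thus the hypothesis of the original index theorem is automatic through dimension 95, and it is a real restriction in every dimension $4m-1\ge115$. In Subsection 5.4 we deduce from a theorem of Devalapurkar that $\sigma(A_{4m-1})=tmf_{4m-1}$ for all $m$. This answers the second open problem of [BN].

### 1.2 Earlier work

The equality $b^{an}=b^{tmf}\circ\sigma$ on all of $MString_{4m-1}$ was conjectured in [BN] and is known. Bunke [Bu] proved an index theorem for all complex twists, which gives this equality up to a loss of two-torsion for odd $m$. Berwick-Evans [BE] proved the conjecture, and Tachikawa and Yamashita [TY] computed $b^{tmf}$ by Anderson duality.

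The equality of the two outer terms in Theorem 1.1 is a real version of Bunke's theorem. It follows from a mod $k$ index theorem of the kind proved in [FM, Zh]. What is new in Theorem 1.1 is the uniform and optimal denominator. For the Witten series a bound on the order can be read off from $tmf_*$, but this says nothing about other twists or about the existence of $V$.

The odd primary part of Theorem 1.2 is known. There is no $p$-torsion for $p\ge5$ [Gi], and Hovey and Ravenel [HR] showed that 3 annihilates the 3-torsion. We know of no earlier bound at the prime 2. The equality in Theorem 1.3 was shown for $m\le10$ in [BN].

### 1.3 The method

As in [HR], we simplify $MString$ by smashing it with a finite complex with even cells. We use the dual of the complex $DA(1)$ of Hopkins and Mahowald [Mat].

In Section 2 we compute enough of the resulting Adams $E_2$-term to see that it is even and free of $h_0$-torsion in positive filtration. This builds on the description of $H_*MString$ in [St, BM, Pe, Ba1]. For the related analysis of $MString\wedge ko$ see [Da]. In Section 3 we combine this with the trace of $tmf_1(3)$ over $tmf$ to prove Theorem 1.2. Theorems 1.1 and 1.3 are proved in Sections 4 and 5.

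### 1.4 Open problems

1. Is $A_{99}=MString_{99}$? We have not been able to decide this case.
2. What is the common kernel of the invariants $b^{an}_\rho$?

## 2 The homology of $MString$

In Sections 2 and 3 spectra are localized at 2. Homology has coefficients in $\mathbb F_2$, and the Steenrod algebra $\mathcal A$ acts on it by the dual operations, which lower degrees. Let $\mathcal E\subset\mathcal A(2)$ be the exterior algebra on the Milnor primitives $Q_0,Q_1,Q_2$. These are derivations of degrees $d_i=2^{i+1}-1$. We write $\alpha(n)$ for the number of ones in the binary expansion of $n$.

### 2.1 Generators

The coaction $\psi$ on $H_*MO=\mathbb F_2[b_1,b_2,\dots]$ sends $b(t)=t+\sum b_nt^{n+1}$ to $b(\xi(t))$, where $\xi(t)=\sum\xi_jt^{2^j}$. Define elements $s_n$ and polynomial generators $a_n$, both of degree $n$, by
$$\frac{t\,b'(t)}{b(t)}=\sum_{n\ge0}s_nt^n,\qquad \frac{b(t)}t=\prod_{k\text{ odd},\ j\ge0}AH\big(a_{k2^j}t^{k2^j}\big)^{1/k}.$$
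Here $AH$ is the Artin–Hasse exponential, so $AH'(y)/AH(y)=\sum_j y^{2^j-1}$. We have $s_0=1$, and $s_{k2^j}=a_k^{2^j}$ for odd $k$. Put $s_n=0$ for $n<0$.

Since $\xi'(t)=1$, the coaction sends $\sum s_nt^{n-1}$ to $\sum s_n\xi(t)^{n-1}$. Hence
$$Sq^ks_n=\tbinom{n-k-1}{k}s_{n-k},\qquad Q_is_n=n\,s_{n-d_i}.\tag{1}$$
Moreover $Q_ib/b=t^{d_i}\sum s_nt^n$. Computing the left side from the product formula gives, for odd $k$,
$$\sum_{j=0}^r a_{k2^j}^{\,2^{r-j}-1}\,Q_ia_{k2^j}=s_{k2^r-d_i}.\tag{2}$$

We use Stong's theorem [St] in the form given by Baker ([Ba1], [Ba2, Appendix]). It says that $H_*MString$ embeds in $H_*MO$ as
$$\mathbb F_2\big[a_n^{e(n)}\mid n\ge1\big],\qquad e(n)=2^{\max(0,\,4-\alpha(n))}.$$
The same holds for $H_*MSpin$ with 3 in place of 4.

Let $J=\mathbb F_2[s_1^8,s_3^4,s_7^2,s_{15},s_{31},\dots]$, with augmentation ideal $J^+$, and put
$$N:=H_*MString/(J^+)=\mathbb F_2\big[a_n^{e(n)}\mid n\ne2^r-1\big].$$

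**Lemma 2.1** (cf. [BM, Pe]). *$N$ is an $\mathcal A(2)_*$-comodule algebra, and $H_*MString\cong\mathcal A_*\square_{\mathcal A(2)_*}N$.*

*Proof.* Let $\zeta(t)$ be the compositional inverse of $\xi(t)$. Then $\psi(s_n)=\mathrm{Res}\,\zeta(t)^{-n}\,db/b$. For $n=2^r-1$ we have $\zeta^{-n}=\zeta\cdot\zeta^{-2^r}=\sum_{j\le r}\zeta_jt^{2^j-2^r}+O(t)$. Therefore
$$\psi(s_{2^r-1})=\sum_j\zeta_j\otimes s_{2^{r-j}-1}^{2^j}.$$
So $J$ is a subcomodule algebra isomorphic to $\mathcal A_*\square_{\mathcal A(2)_*}\mathbb F_2$, and $J^+$ generates an $\mathcal A(2)$-invariant ideal. The induced map $H_*MString\to\mathcal A_*\square_{\mathcal A(2)_*}N$ is a map of free $J$-modules. It reduces to the identity of $N$ modulo $J^+$, so it is an isomorphism. $\square$

The same argument gives an algebra $N^{Spin}$ with $H_*MSpin\cong\mathcal A_*\square_{\mathcal A(1)_*}N^{Spin}$.

We call $n$, and also $a_n$, *basic* if $\alpha(n)\ge4$ and $n\ne2^r-1$. Let $C\subset N$ be generated by the squares of the basic generators and by all the other generators. Squaring is an isomorphism $N^{Spin}\to C$ which doubles degrees. In particular $C$ is even, stable under $\mathcal A(2)$, and annihilated by every $Q_i$. It vanishes in degrees $1,\dots,15$, and so does $N$.

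The $C$-module $N$ is free on the square-free monomials in the basic generators. Put
$$W:=\bigoplus_{n\text{ odd and basic}}C\,s_n .$$
By (1) we have $Q_iW\subseteq C$.

### 2.2 Margolis homology

**Lemma 2.2.** *For $i=0,1,2$ we have $\ker(Q_i:N\to N)=C+Q_iN$ and $C\cap Q_iN=Q_iW$.*

*Proof.* Write $d=d_i$. Subadditivity of $\alpha$ gives
$$\alpha(j+d)\le\alpha(j)\ \text{ for odd }j,\qquad \alpha(j+d)\le\alpha(2j+d)\ \text{ for all }j.\tag{3}$$
For the first inequality write $j+d=(j-1)+2^{i+1}$. For the second use $\alpha(2j+d)=\alpha(j+2^i-1)+1$.

Let $n$ be even and basic. Then $\alpha(n-d)\ge4$ by (3). Also $n-d\neq2^r-1$, since $\alpha(2^r+d-1)\le3$. So $n-d$ is basic. By (2), the element $u_n:=Q_ia_n$ equals $s_{n-d}$ modulo decomposables.

Let $S$ be the set of odd basic $n$ with $\alpha(n+d)\le3$. Replacing the generators $s_{n-d}$ by the $u_n$, we obtain
$$N=\mathbb F_2[a_n,u_n\mid n\text{ even and basic}]\otimes N_0 .$$
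Here $N_0$ is generated by the $s_n$ with $n\in S$ and by the non-basic generators. The first factor has $Q_i$-homology $\mathbb F_2[a_n^2]$.

For $n\in S$ write $n-d=2^hj$ with $j$ odd and $h\ge1$. Then $Q_is_n=s_j^{2^h}$ and
$$\alpha(2^{h-1}j+d)=\alpha(n+d)\le3<\alpha(2^hj+d).\tag{4}$$
By (3), the number $\alpha(2^lj+d)$ is a nondecreasing function of $l$. Hence $j$ determines $h$, and $\alpha(j+d)\le3$.

Next we exclude $j=2^r-1$. In that case $h\le i$ would give $\alpha(n)\le i+1\le3$, and $h=i+1$ would give $n=2^{r+i+1}-1$. For $h\ge i+2$ both sides of (4) would equal $r+i+1$.

Consequently $j\in S$ or $\alpha(j)\le3$. The elements $Q_is_n$, $n\in S$, are therefore powers of distinct polynomial generators of $C\cap N_0$. So $N_0$ is the Koszul complex of a regular sequence in $C\cap N_0$. Altogether, the $Q_i$-homology of $N$ is
$$C/\big(u_n^2\ (n\text{ even and basic}),\ Q_is_n\ (n\in S)\big).$$

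It remains to see that $u_n^2$ lies in the ideal $Q_iW$ of $C$. For $\alpha(k)\ge4$ the square of (2) reads
$$\sum_{j=0}^r\big(a_{k2^j}^{\,2^{r-j}-1}\big)^2(Q_ia_{k2^j})^2=Q_is_{k2^{r+1}-d},$$
and $s_{k2^{r+1}-d}\in W$ by (3). Induction on $r$ completes the proof. $\square$

Put $\bar N=N/C$. By the lemma, the $Q_i$-homology of $N$ is even and represented by elements of $C$. That of $\bar N$ is odd and represented by elements of $W$. In both cases the representatives are annihilated by all three $Q_j$.

### 2.3 Ext over $\mathcal E$

For a bounded below $\mathcal E$-module $L$, consider the complex $L[v_i,\dots,v_2]$ with differential $\partial=\sum_{j\ge i}v_jQ_j$. Let $H_i^l(L)$ be its cohomology in polynomial degree $l$. Parity always refers to the degree in $L$. We have $H_0^l(L)=\mathrm{Ext}^l_{\mathcal E}(\mathbb F_2,L)$, and for $l\ge1$ the group $H_2^l(L)$ is the $Q_2$-homology of $L$.

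**Lemma 2.3.** *Let $i\le1$. Suppose that the $Q_i$-homology of $L$ is concentrated in one parity, and that $H_i^l(L)\to H_{i+1}^l(L)$ is onto for all $l\ge1$. Then for $l\ge1$ the group $H^l_i(L)$ is concentrated in that parity, and $v_i$ acts injectively on it.*

*Proof.* Injectivity follows from the exact sequence
$$H_i^l\to H_{i+1}^l\to H_i^l\xrightarrow{v_i}H_i^{l+1}.$$
Let $z$ be a cycle of the other parity, and let $z_0$ be its component of highest degree in $L$. Since $d_i<d_j$ for $j>i$, we have $Q_iz_0=0$. Thus $z_0=Q_iy$, and the cycle $v_iz-\partial y$ has a smaller highest degree. Repeating this, we find that a power of $v_i$ annihilates the class of $z$. By injectivity the class is zero. $\square$

Write $Q:=Q_0Q_1Q_2$.

**Proposition 2.4.**

1. *For $l\ge1$ the group $\mathrm{Ext}^l_{\mathcal E}(\mathbb F_2,N)$ is even, and $v_0$ acts injectively on it.*
2. *Every odd element of $N$ annihilated by $Q_0,Q_1,Q_2$ lies in $QN$.*

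*Proof.* By the end of Subsection 2.2, Lemma 2.3 applies with $i=1$ to both $N$ and $\bar N$. For $l\ge1$ the group $H_1^l(N)$ is therefore even, while $H_1^l(\bar N)$ is odd. The map between them vanishes, so $H_1^l(N)$ is represented by elements of $C[v_1,v_2]$. These are also cycles in $N[v_0,v_1,v_2]$. Lemma 2.3 with $i=0$ now gives the first assertion.

Let $z$ be as in the second assertion. The class $v_0z\in H^1_0(N)$ is odd, hence zero. So $z=Q_0y$ with $Q_1y=Q_2y=0$. The class $v_1\bar y\in H_1^1(\bar N)$ is even, hence zero. So $\bar y=Q_1\bar w$ with $Q_2\bar w=0$. Modulo the image of $W$, which $Q_1$ annihilates in $\bar N$, we have $\bar w=Q_2\bar u$. Therefore $y\in Q_1Q_2u+C$ and $z=Qu$. $\square$

## 3 Torsion in string bordism

### 3.1 The eight-cell complex

The finite spectrum $D=DA(1)$ has eight cells, of even dimensions between 0 and 12, and $H^*D\cong\mathcal A(2)/\!/\mathcal E$ as an $\mathcal A(2)$-module. By [Mat, Theorems 1.1 and 1.2] we have $H^*tmf\cong\mathcal A/\!/\mathcal A(2)$, and there is an equivalence of $tmf$-modules
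$$tmf\wedge D\simeq tmf_1(3).$$
The right side is a commutative $tmf$-algebra [HL]. Let $D^\vee$ be the dual of $D$, and put $X=MString\wedge D^\vee$.

**Proposition 3.1.** *The mod 2 Hurewicz map of $X$ is injective on the torsion subgroup of $\pi_*X$, and it vanishes on $\pi_0X$.*

*Proof.* The finite Hopf algebra $\mathcal A(2)/\!/\mathcal E$ is self-dual as a module, up to a shift by 12. By Lemma 2.1 and change of rings, the Adams spectral sequence of $X$ has
$$E_2=\mathrm{Ext}_{\mathcal E}(\mathbb F_2,\Sigma^{-12}N),$$
with $h_0$ acting as $v_0$. The parity of the stem is the parity used in Section 2. Since $N_{12}=0$, the Hurewicz map vanishes on $\pi_0X$.

We show by induction on the page that all differentials vanish. By Proposition 2.4, a differential on an even class has zero target. An odd class has filtration zero and is annihilated by $h_0$. Its differential is then annihilated by $h_0$ and has positive filtration, so it is zero too.

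Hence $h_0$ is injective on $E_\infty$ in positive filtration. Every nonzero element of $\pi_*X$ of positive Adams filtration therefore has infinite order. $\square$

**Lemma 3.2.** *There is a map $g:D\to MString$ whose restriction to the bottom cell is $8u$, for a unit $u\in\mathbb Z_{(2)}$.*

*Proof.* The $tmf$-module $tmf_1(3)$ is dualizable, with Euler characteristic $\chi(D)=8$. Multiplication followed by the trace is a $tmf$-linear map
$$tmf_1(3)\to\mathrm{End}_{tmf}(tmf_1(3))\to tmf$$
which sends 1 to 8. The bottom cell of $D$ generates $\pi_0tmf_1(3)=\mathbb Z_{(2)}$. So we obtain a map $D\to tmf$ with the required restriction.

By Lemma 2.1, the unital map $\sigma$ is an isomorphism in homology in degrees below 16. Since $D$ has dimension 12, our map lifts to $MString$. $\square$

### 3.2 Proof of Theorem 1.2

Regard $g$ as an element of $\pi_0X$, and let $y\in\pi_*MString$ be 2-primary torsion. The product $y\cdot g\in\pi_*X$ is torsion. Its Hurewicz image vanishes, because that of $g$ does. So $y\cdot g=0$ by Proposition 3.1.

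The dual of the bottom cell induces an $MString$-linear map $X\to MString$ which sends $g$ to $8u$. Hence $8y=0$.

The odd torsion is annihilated by 3 [Gi, HR]. Finally, $MString_3\cong\mathbb Z/24$ shows that the exponent is exactly 24. $\square$

## 4 The index theorem

### 4.1 The invariants

Let $M$ be a closed Riemannian spin manifold of dimension $4m-1$, and let $F$ be a real bundle with metric connection. We write
$$\eta(M,F)=-\tfrac12(\eta_{APS}+\dim\ker)$$
for the Dirac operator twisted by $F$. Modulo $\kappa_m^{-1}\mathbb Z$ this agrees with the invariant defined in [BN] by real tamings. The series $\eta_\rho(M)$ is obtained by taking for $F$ the coefficients of $\rho(TM-\dim M)$.

Let $V$ be a compact spin $4m$-manifold whose geometry is a product near the boundary. The theorem of [APS] gives
$$\mathrm{ind}_\rho(V):=\kappa_m\Big(\int_V\Phi_\rho+\eta_\rho(\partial V)\Big)\in\mathbb Z[[q]].\tag{5}$$
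For odd $m$, integrality uses the quaternionic structure on spinors.

The Atiyah–Bott–Shapiro orientation twisted by $\rho$ is a map $\hat\rho:MSpin\to KO[[q]]$. Let $y\in MString_{4m-1}$. This group is finite, so we can choose $k$ with $ky=0$ and a lift $\tilde y\in\pi_{4m}(MString/k)$. Our sign convention is that a manifold $V$ with $\partial V=kM$ represents a lift of $[M]$. Then $\hat\rho(\tilde y)$ lies in $\pi_{4m}(KO[[q]]/k)=(\mathbb Z/k)[[q]]$.

**Definition 4.1.** We set $b^{top}_\rho(y):=\big[\frac1k\hat\rho(\tilde y)\big]\in T$.

Two lifts differ by a closed string manifold. On such a manifold $p_1$ vanishes, so its image under $\hat\rho$ lies in $\mathcal M$. The construction is also compatible with replacing $k$ by a multiple. Hence $b^{top}_\rho$ is well defined.

For the Witten series, $\hat\rho$ restricted to $MString$ factors through $\sigma$. In that case Definition 4.1 is the description of $b^{tmf}\circ\sigma$ with $\mathbb Q/\mathbb Z$-coefficients in [BN, §4.3], up to the sign convention for the Bockstein map.

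### 4.2 The mod $k$ index

The next proposition is a real form of the theorem of Freed and Melrose [FM]; see also [Zh]. We include a short proof. It uses the following consequence of [ABP]:

(∗) A closed spin manifold of dimension $\equiv3 \pmod 4$ is a spin boundary if and only if its Stiefel–Whitney numbers vanish.

**Proposition 4.2.** *Let $V$ be a compact spin $4m$-manifold whose boundary consists of $k$ copies of $M$, all with the same geometry. Then $\mathrm{ind}_\rho(V)\equiv\hat\rho[V]\pmod k$.*

*Proof.* We may assume that $\rho\in\Lambda$. Let $\delta_\rho(V)\in\mathbb Z/k$ be the difference of the two sides.

Suppose first that $M=\partial Z$ as a spin manifold. The closed manifold $V\cup-kZ$ represents $[V]\in\pi_{4m}(MSpin/k)$. By the Atiyah–Singer theorem and (5), its image under $\hat\rho$ is $\mathrm{ind}_\rho(V)-k\,\mathrm{ind}_\rho(Z)$. So $\delta_\rho(V)=0$.

In general, let $B$ be an almost parallelizable closed spin 8-manifold with $\hat A(B)=1$. Its signature is $-224$, so its Euler characteristic is even, and all its Stiefel–Whitney numbers vanish. By (∗), the product $M\times B$ is a spin boundary. Thus $\delta_\rho(V\times B)=0$.

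Grade $\Lambda$ by $|\lambda^i|=i$, and assume that $\rho$ is homogeneous. Then
$$\rho(F+F')=\rho(F)+\sum\rho'(F)\,\rho''(F')\quad\text{with }|\rho'|<|\rho|.$$
The invariant $\eta_{APS}$ of an exterior product on $M\times B$ is $\eta_{APS}$ on $M$ times the index on $B$. The kernel on the product has dimension $h(h^++h^-)$, where $h$ and $h^\pm$ are the dimensions of the kernels on $M$ and $B$. For odd $m$ the number $h$ is even. So
$$\eta(M\times B,F\boxtimes F')\equiv\eta(M,F)\,\mathrm{ind}(B,F')\pmod{\kappa_m^{-1}\mathbb Z}.$$
The characteristic forms and the topological index are multiplicative as well, and $\kappa_{m+2}=\kappa_m$. Therefore
$$0=\delta_\rho(V\times B)=\delta_\rho(V)+\sum\delta_{\rho'}(V)\,\hat\rho''[B].$$
Induction on $|\rho|$ gives $\delta_\rho(V)=0$. $\square$

### 4.3 Proof of Theorem 1.1

Since $MString_{4m-1}$ is finite, Theorem 1.2 provides $V$. Extend the geometric string structure of the 24 copies of $M$ over $V$, as is possible by [Wa]. We obtain a form $H_V$ with $2\,dH_V=p_1$ which restricts to $H_M$ on each copy. Stokes' theorem gives
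$$\int_V\Phi_\rho=48\int_MH_M\wedge\tilde\Phi+\int_V\Theta .$$
Inserting this in (5), we get
$$\tfrac1{24}\,\mathrm{ind}_\rho(V)=\kappa_m\Big(\eta_\rho(M)+2\int_MH_M\wedge\tilde\Phi\Big)+\frac{\kappa_m}{24}\int_V\Theta .$$
The last term lies in $\mathcal M$, which proves the first equality. The second is Proposition 4.2 with $k=24$.

By [BN, §3.7], the invariant $b^{an}$ of a generator of $MString_3$ has order 24. So no smaller denominator is possible. $\square$

## 5 The subgroup $A_{4m-1}$

### 5.1 Reduction to algebra

Let $n=4m-1$. By (∗), the group $A_n$ is the kernel of the mod 2 Hurewicz map of $MString$. Call an element of $N$ *invariant* if it is annihilated by the augmentation ideal of $\mathcal A(2)$. Let $\theta'\in\mathcal A(2)$ lift the top class of $\mathcal A(2)/\!/\mathcal E$, so that $\theta'Q$ is the top class of $\mathcal A(2)$. We have two criteria.

* If $N_n$ has no nonzero invariant element, then $A_n=MString_n$. Indeed, Hurewicz images are primitive, and by Lemma 2.1 the primitives are the invariants of $N$.
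* If $\theta'QN$ is nonzero in degree $n$, then $A_n\neq MString_n$. Indeed, the dual of $N$ then has a free $\mathcal A(2)$-summand generated in degree $n$. So $H^*MString$ has a free $\mathcal A$-summand generated in that degree. By [Mar], $\Sigma^nH\mathbb F_2$ splits off from $MString_{(2)}$, and its bottom class has nonzero Hurewicz image.

**Lemma 5.1.**

1. *$C$ has no nonzero invariants in degree $2k$ if $k$ is odd and $k\le27$ or $k=31$.*
2. *$\theta'C$ is nonzero in degree $2k$ for $k=20,29,33$ and for all odd $k\ge37$.*

*Proof.* By [ABP], $H^*MSpin$ is a sum of cyclic modules with generators in even degrees and of a free module. Let $\mu_k$ be the number of free generators in degree $k$. These numbers are tabulated in [BN, §10]. They vanish for odd $k\le27$ and for $k=31$. They are nonzero for $k=20,29,33,37,39,41,43$.

For odd $k$, the invariants of $N^{Spin}$ in degree $k$ have dimension $\mu_k$. Since $C$ is the double of $N^{Spin}$, the first assertion follows.

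Suppose that $\mu_k\ne0$. Write a free generator of $\mathcal A\otimes_{\mathcal A(1)}(N^{Spin})^*$ in degree $k$ as $1\otimes y+\sum\phi_j\otimes y_j$ with $|\phi_j|>0$. For large $r$, the top class of $\mathcal A(r)$ annihilates the $\phi_j$, and it is a left multiple of the top class of $\mathcal A(1)$. So the latter does not annihilate $y$. After dualizing and doubling, $\theta'C$ is nonzero in degree $2k$.

The remaining degrees are reached by multiplying with powers of the invariant element $a_2^8\in C_{16}$. $\square$

### 5.2 Classes outside $A_{4m-1}$

The basic numbers begin as follows:
$$\text{odd: }23,27,29,39,43,45,47,51,53,\dots\qquad\text{even: }30,46,54,58,60,62,78,86,90,92,\dots$$
In $N$ we have $s_{16}=s_{24}=s_{48}=0$. The elements $s_{20},s_{22},s_{26},s_{36},s_{38},s_{42}$ are among the polynomial generators of $C$. By (1), $s_{20}$ is invariant, and
$$Sq^2s_n=s_{n-2}\ \text{ for }n\equiv1,2\pmod 4,\qquad Sq^2s_n=0\ \text{ for }n\equiv0,3\pmod4 .$$

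Let $N^{(r)}$ be the $C$-subalgebra generated by the basic generators of degree less than $r$. It is stable under $\mathcal A(2)$. For odd basic $r$, the Cartan formula gives
$$\phi(s_r\gamma+N^{(r)})\subseteq s_r\,\phi(\gamma)+N^{(r)}\qquad(\gamma\in C,\ \phi\in\mathcal A(2)).\tag{6}$$

For odd $k$ with $\alpha(k)\ge4$, formula (2) reads
$$Q_ia_{2k}=s_{2k-d_i}+s_ks_{k-d_i}\in W,\qquad Q_ia_{4k}=s_{4k-d_i}+a_{2k}Q_ia_{2k}+s_k^3s_{k-d_i}.\tag{7}$$
In particular $Qa_{2k}=0$. Write $a=a_{30}$. Then
$$(Q_0a,\ Q_1a,\ Q_2a)=(s_{29},\ s_{27},\ s_{23}),\qquad(Q_1Q_2a,\ Q_0Q_2a,\ Q_0Q_1a)=(s_{20},\ s_{22},\ s_{26}).$$

Put $[n,n']=Q(a_na_{n'})$, of degree $n+n'-11$. Also put $x=Qa_{60}$, $x'=Qa_{92}$ and $x''=Q(a\,s_{45}s_{47})$, of degrees 49, 81 and 111. The Leibniz rule and (7) give the following expansions:
$$\begin{aligned}
x&=s_{29}s_{20}+s_{27}s_{22}+s_{23}s_{26},\\
x'&=s_{45}s_{36}+s_{43}s_{38}+\cdots,\\
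x''&=s_{47}\,(s_{20}s_{44}+s_{22}s_{42}+s_{26}s_{38})+\cdots,\\
[30,n]&=s_{n-1}s_{20}+s_{n-3}s_{22}+\cdots\qquad(n=46,54,58,60,62,92),\\
[46,n]&=s_{n-1}s_{36}+s_{n-3}s_{38}+\cdots\qquad(n=54,60),\\
[54,60]&=s_{59}s_{44}+s_{57}\,(s_{46}+s_{20}s_{26})+\cdots,\\
[60,62]&=a_{62}\,x+s_{61}\,(s_{50}+s_{23}s_{27}+a\,s_{20})+\cdots .
\end{aligned}\tag{8}$$
In each line the dots lie in $N^{(r)}$, where $s_r$ is the leading factor of the last displayed term.

**Proposition 5.2.** *$A_{4m-1}\neq MString_{4m-1}$ for $m=27$ and for all $m\ge29$.*

*Proof.* Let $c\in C$ satisfy $\theta'c\neq0$. By (6) and (8),
$$\theta'Q(a_{60}c)\in s_{29}s_{20}\,\theta'c+N^{(29)},\qquad\theta'Q(a\,a_{60}c)\in s_{59}s_{20}\,\theta'c+N^{(59)} .$$
Both elements are therefore nonzero. By Lemma 5.1, the first occurs in degrees $107$, $115$ and all degrees $4m-1\ge123$. The second occurs in degree $79+40=119$. $\square$

### 5.3 The remaining dimensions

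In this subsection $n\equiv3\pmod4$, and $n\le95$ or $n\in\{103,111\}$.

**Lemma 5.3.** *$QN_{n+11}$ is spanned by $C$-multiples of the elements listed in (8) and of $[46,58]$.*

*Proof.* Write $u\sim v$ if $Q(u-v)$ lies in the $C$-span of these elements. Since $C$ vanishes in degrees $1,\dots,15$, it suffices to treat square-free monomials in the basic generators whose degree is even and at most 106, or equal to 114 or 122.

The operator $Q$ annihilates $C$, $W\cdot W$, and $a_{2k}$ for odd $k$. The other single generators in the range are $a_{60}$ and $a_{92}$. The products of two even generators in the range all appear in our list. There remain the monomials $a_ls_rs_{r'}$ with $l$ even, and $s_{23}s_{27}s_{29}s_{43}$.

Let $w\in W$. Applying $QQ_i=0$ to $a_{2l}w$ and to $a_la_{l'}w$, and using (7), we get
$$a_l(Q_ia_l)w\sim0\quad(l=30,46),\qquad a_l(Q_ia_{l'})w\sim a_{l'}(Q_ia_l)w\quad([l,l']\text{ in the list}).\tag{9}$$
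The first relation shows that $a\,s_rw\sim0$ for $r\le29$. Applying $Q$ to $Q_0(a\,s_{23}s_{27}s_{43})$ then shows that $s_{23}s_{27}s_{29}s_{43}\sim0$.

If $l>30$, a monomial $a_ls_rs_{r'}$ in our range has $l\le62$, and one of its odd factors is some $Q_ia$. By (9) and (7),
$$a_l(Q_ia)w\sim a(Q_ia_l)w\sim a\,s_{l-d_i}w .$$
We are left with $a\,s_rs_{r'}$ for $r,r'\ge39$. The possible pairs are $(39,45)$, $(39,53)$ and $(45,47)$, and the last one gives $x''$. For the other two, the relations above yield
$$a\,s_{39}s_{45}\sim a_{46}s_{23}s_{45}\sim a_{46}(Q_0a_{46})s_{23}\sim0,$$
$$a\,s_{39}s_{53}\sim a_{46}s_{23}s_{53}\sim a_{46}(Q_0a_{54})s_{23}\sim a_{54}(Q_0a_{46})s_{23}\sim a_{54}s_{23}s_{45}\sim a\,s_{47}s_{45}.\qquad\square$$

**Proposition 5.4.** *$N_n$ contains no nonzero invariant element.*

*Proof.* Let $z\in N_n$ be invariant. By Proposition 2.4 it lies in $QN_{n+11}$, so Lemma 5.3 applies. We use that $C$ vanishes in degrees $1,\dots,15,18,30,34$. Moreover $C_{22}$, $C_{24}$ and $C_{26}$ are spanned by $s_{22}$, $a_6^4$ and $s_{26}$, respectively.

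We eliminate the coefficients of $z$ by two rules, in which $\gamma,\gamma',c\in C$.

(R1) If $z\in s_r\gamma+N^{(r)}$, then $\gamma$ is invariant, by (6). If moreover $\gamma=c\,s_{20}$, then $c$ is invariant. In each application below, Lemma 5.1(1) then gives $c=0$.

(R2) If $z\in s_{r+2}\gamma+s_r\gamma'+N^{(r)}$, then the coefficient of $s_r$ in $Sq^2z$ vanishes. This says that $Sq^2\gamma'=0$ if $r\equiv1\pmod 4$, and that $Sq^2\gamma'=\gamma$ if $r\equiv3\pmod4$.

*The cases $n\le95$ and $n=111$.* For degree reasons,
$$z=c_1x+c_2[30,46]+c_3[30,54]+c_4[30,60]+c_5[46,60]+c_6[46,54]+\lambda_1x''+\lambda_2[60,62]+\lambda_3[30,92].$$
Here $c_j\in C$ and $\lambda_j\in\mathbb F_2$, and the last four terms occur only for $n=111$.

1. (R2) with $r=89$ gives $\lambda_3s_{20}=0$, so $\lambda_3=0$.
2. Since $Sq^1x=0$, the coefficient of $s_{61}$ in $Sq^2z$ is $\lambda_2(s_{22}s_{26}+s_{20}Sq^2a)$. So $\lambda_2=0$.
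3. The elements $c_4,c_5$ can be nonzero only in degrees $0,16,32$, where $Sq^2$ vanishes on $C$. So (R2) with $r=57$ gives $c_4s_{20}=c_5s_{36}$. As $|c_5|\le16$, we get $c_5=c_4=0$.
4. (R2) with $r=51$ gives $(Sq^2c_3)s_{22}=(Sq^2c_6)s_{38}$. If $c_6\ne0$, then $c_6=s_{22}$ and the right side is $s_{20}s_{38}$, which is not divisible by $s_{22}$. So $c_6=0$. Then $c_3=0$ by (R1) with $r=53$.
5. Applying $Sq^2$ to the coefficient of $s_{47}$ in $x''$ gives $s_{20}s_{42}+s_{20}^2s_{22}+s_{26}s_{36}\neq0$. So $\lambda_1=0$ by (R1).
6. (R1) with $r=45$ and then with $r=29$ gives $c_2=c_1=0$.

*The case $n=103$.* Now
$$z=c_1x+c_2[30,46]+c_3x'+c_4[30,58]+c_5[30,60]+c_6[30,62]+\lambda[54,60],$$
where $c_1,\dots,c_6$ have degrees $54,38,22,26,24,22$.

(R1) with $r=61$ gives $c_6=0$. Since $Sq^2$ vanishes on $C_{24}$ and $C_{26}$, (R2) with $r=57$ gives $c_5s_{20}=\lambda s_{22}^2$. Hence $c_5=\lambda=0$, and then $c_4=0$ by (R1) with $r=57$.

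(R2) with $r=43$ gives $(Sq^2c_2)s_{22}=(Sq^2c_3)s_{38}$, so $c_3=0$ as in step 4. Finally $c_2=c_1=0$ as in step 6. $\square$

Propositions 5.2 and 5.4, together with the criteria of Subsection 5.1, prove Theorem 1.3.

### 5.4 The image in $tmf$

Devalapurkar [De, Theorem 1.2] constructs a spectrum $Y$ with mod 2 homology $\mathbb F_2[\zeta_1^8,\zeta_2^4]$ and a map $Y\to MString$ such that $\pi_*Y\to\pi_*tmf$ is onto. This preprint is used only for the following consequence.

**Corollary 5.5.** *$\sigma(A_{4m-1})=tmf_{4m-1}$ for all $m\ge1$.*

*Proof.* The homology of $Y$ is even, so every class in $\pi_{4m-1}Y$ has zero Hurewicz image. By (∗), its image in $MString_{4m-1}$ lies in $A_{4m-1}$. $\square$
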